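\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pl}{\operatorname{pl}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{On list decoding random linear codes near capacity\\ with large error rates, over all fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wootters proved that a random linear code over $\F_q$ of rate $\Omega(\eps^2/\log q)$ is list decodable up to radius $(1-1/q)(1-\eps)$ with lists of size $O(1/\eps^2)$. For large $q$ this rate is far below capacity. Later results approach capacity, but they keep the lists this short only when $q=O(1/\eps)$ or when $q$ is exponential in $1/\eps$. We show that lists of size $O_\gamma(1/\eps^2)$ suffice at a $1-\gamma$ fraction of capacity for \emph{every} $q$ and $\eps$. Once $q\ge Q_\gamma/\eps^2$, the list size drops to $O(1/(\gamma^2\eps))$. For fixed $\gamma$, both this list size and this field size are optimal up to constant factors. Our framework also applies at constant rates $R$. There we show that a random linear code is $(1-R-\delta,O(1/\delta))$-list decodable over fields of size $2^{O(1/\delta)}$. This field size is optimal, and improves on $2^{O(\log(1/\delta)/\delta)}$.
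\end{abstract}

\section{Introduction}

An error correcting code $\cC\subseteq\F_q^n$ should have high rate $R=\log_q|\cC|/n$, and its codewords should not cluster. List decoding measures clustering directly: $\cC$ is \emph{$(\rho,L)$-list decodable} if no Hamming ball of relative radius $\rho$ holds more than $L$ codewords. Bounded lists are possible at all rates below the \emph{capacity} $R_*=1-H_q(\rho)$, where $H_q$ is the $q$-ary entropy function, and at no rate above it.

A \emph{random linear code} of rate $R$ is a uniformly random subspace of $\F_q^n$ of dimension $\lfloor Rn\rfloor$. These codes are the usual benchmark for structured families. Their codewords are only pairwise independent, and the difficulty in analyzing them is to control lists with many linear dependencies.

This paper concerns large error rates, $\rho=(1-1/q)(1-\eps)$. We show that random linear codes come within any constant factor of capacity with short lists, whatever the relation between $q$ and $\eps$.

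\subsection{Related Work}
For $\eps\le1/2$ the capacity is $R_*=\Theta(\eps\ln(1+q\eps)/\ln q)$. Improving on Cheraghchi, Guruswami, and Velingker~\cite{cgv}, Wootters proved the following.

\begin{theorem}[Theorem 2 in \cite{woo}]\label{thm:woo}
For every prime power $q$ and every $\eps>0$, a random linear code of some rate $\Omega(\eps^2/\log q)$ is $(\rho,O(1/\eps^2))$-list decodable with probability $1-o(1)$.
\end{theorem}

This rate misses capacity by a factor of order $\ln(1+q\eps)/\eps$. Rudra and Wootters reduced the loss to a factor polylogarithmic in $q$ and $1/\eps$~\cite{rw14}. They later reached rate $(1-\gamma)R_*$ over large fields, with quasipolynomial list sizes~\cite{rw18}.

A second line of work fixes $q$ and $\rho$ and considers rate $R_*-\delta$. It begins with the list size $q^{O(1/\delta)}$ of Zyablov and Pinsker~\cite{zp} and continues through \cite{ghk,lw,gls}. The list size is now known to be $H_q(\rho)/\delta+O_{q,\rho}(1)$, by work of Yuan and Zhu~\cite{yz} and Silas~\cite{silas}. The additive term depends on $q$ and $\rho$, so this does not settle our regime. Kumar and Mon~\cite{km} used the polynomial method to prove the uniform bound $16q(H_q(\rho)/\delta+1)$, and their method has been sharpened as follows.

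\begin{theorem}[\cite{yz}]\label{thm:yz}
For $0<\delta<R_*$, a random linear code of rate $R_*-\delta$ is $(\rho,L)$-list decodable with probability $1-o(1)$, where
$L=\lfloor (q-1)/(q^{\delta/(H_q(\rho)+\delta)}-1)\rfloor+1$.
\end{theorem}

For $\delta=\gamma R_*$ and $q\le\mathrm{poly}(1/\eps)$, this list size has order $q/(\gamma\eps\ln(1+q\eps))$. That is $O(1/(\gamma\eps^2))$ when $q=O(1/\eps)$, but it grows almost linearly in $q$ afterwards.

Finally, for very large fields, Alrabiah, Guo, Guruswami, Li, and Zhang~\cite{agglz} proved $(1-R-\delta,O(1/\delta))$-list decodability with $q=2^{O(1/\delta^2)}$. Goyal and Guruswami~\cite{gg} reduced this to $q=2^{O(\log(1/\delta)/\delta)}$. In our regime $\delta=O(\eps)$, so these statements need fields of size exponential in $1/\eps$.

\subsection{Our contributions}
Our main result covers all field sizes at once.

\begin{theorem}\label{thm:main}
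For every $\gamma\in(0,1)$ there are constants $C_\gamma$ and $Q_\gamma$, depending on nothing else, with the following property. Let $q$ be a prime power, $\eps\in(0,1)$, and $\rho=(1-1/q)(1-\eps)$. With probability $1-e^{-\Omega(n)}$, a random linear code in $\F_q^n$ of rate
\[ R=(1-\gamma)\bigl(1-H_q(\rho)\bigr) \]
is $(\rho,C_\gamma/\eps^2)$-list decodable. If $q\ge Q_\gamma/\eps^2$, then with the same probability it is $(\rho,C_0/(\gamma^2\eps))$-list decodable, where $C_0$ is an absolute constant.
\end{theorem}

Theorem~\ref{thm:main} raises the rate in Theorem~\ref{thm:woo} to nearly all of capacity. For $q=O(1/\eps)$ this already follows from Theorem~\ref{thm:yz}, which has a better dependence on $\gamma$. The new range lies between $q\approx1/\eps$ and exponentially large $q$. For instance, with $\gamma$ fixed and $q$ a large constant times $\eps^{-2}$, the results compare as follows.
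\begin{center}
\begin{tabular}{lll}
 & Rate & List size\\ \hline
Theorem~\ref{thm:woo} & $\Omega(\eps/\log(1/\eps))\cdot R_*$ & $O(\eps^{-2})$\\
Rudra and Wootters \cite{rw18} & $(1-\gamma)R_*$ & quasipolynomial\\
Theorem~\ref{thm:yz} & $(1-\gamma)R_*$ & $O(\eps^{-3}/\log(1/\eps))$\\
Theorem~\ref{thm:main} & $(1-\gamma)R_*$ & $O(\eps^{-1})$
\end{tabular}
\end{center}
None of the three powers of $\eps$ in Theorem~\ref{thm:main} can be improved (Section~\ref{ssec:aside}). Our second result has the optimal dependence on the gap to capacity in the field size.

\begin{theorem}\label{thm:alphabet}
Let $R,\delta>0$ with $R+\delta<1$, let $L\ge1$ be an integer, and let $q\ge\max\{e^{33/\delta},(L+1)^4\}$ be a prime power. With probability $1-e^{-\Omega(n)}$, a random linear code of rate $R$ is $\bigl(\frac{L}{L+1}(1-R-\delta),L\bigr)$-list decodable. In particular, $q\ge e^{33/\delta}$ suffices for $(1-R-2\delta,\lceil1/\delta\rceil)$-list decodability.
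\end{theorem}

For fixed $R$, the capacity bound forces $q\ge2^{\Omega(1/\delta)}$ in the last statement, even for nonlinear codes.

\subsection{Our approach}
We use one property of a random linear code: on each low-dimensional subcode, reading a random coordinate is close in relative entropy to applying a random linear functional. This viewpoint comes from Mosheiff, Resch, Ron-Zewi, Silas, and Wootters~\cite{mrrsw}. As in \cite{rw14,rw18}, we then study the \emph{plurality} of a list, the largest number of its members that share a symbol at a coordinate.

The main obstacle is a union bound over the $q$ possible symbols. We offset it by showing that a set with no dense low-dimensional part has few short linear relations. The proof combines random sampling, in the spirit of Katz and Trevisan~\cite{kt}, with the minimal fragment count of Park and Pham~\cite{pp}. For $q=O(\eps^{-2})$ we cut the list into layers of this kind and add them one at a time. For larger $q$ we repeatedly remove a densest piece; passing to dense subsets is also central to~\cite{rw18}. Theorem~\ref{thm:alphabet} refines an induction along flags that is due to Chen and Zhang~\cite{cz}.

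\subsection{Organization}
Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:suff} introduces the entropy condition and, in an aside, gives the lower bounds. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:gen} proves Theorem~\ref{thm:alphabet} and treats other ensembles.

\section{Definitions and Preliminaries}\label{sec:prelim}
All parameters are fixed as $n\to\infty$, and the constant in $e^{-\Omega(n)}$ may depend on them. We write $y_+=\max\{y,0\}$. A word within relative distance $\rho=(1-1/q)(1-\eps)$ of $w$ agrees with $w$ on at least an $\alpha$ fraction of coordinates, where
\[ \alpha=1/q+\theta,\qquad \theta=(1-1/q)\eps. \]
Note that $\eps/2\le\theta\le\eps\le\alpha$. Define
\[ \psi(\lambda)=\ln\Bigl(1+\frac{e^\lambda-1}{q}\Bigr)-\frac\lambda q,\qquad
\lambda_*=\ln\frac{\alpha q}{1-\eps}=\ln\Bigl(1+\frac{q\eps}{1-\eps}\Bigr),\qquad \psi_*=\psi(\lambda_*). \]
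The function $\psi$ is the log moment generating function of a centered Bernoulli$(1/q)$ variable. It is convex, vanishes at $0$, and increases on $[0,\infty)$. A direct computation gives
\begin{equation}\label{eq:kappa}
\kappa_*:=R_*\ln q=\alpha\ln(\alpha q)+(1-\alpha)\ln(1-\eps)=\lambda_*\theta-\psi_*,
\end{equation}
and $d\kappa_*/d\theta=\lambda_*$. If $\eps\le1/2$ and $0\le s\le1$, then by concavity the value of $\lambda_*$ at $s\eps$ is at least $\ln(1+qs\eps)\ge s\lambda_*/2$. Integrating over $s$,
\begin{equation}\label{eq:kappalow}
\kappa_*\ge\lambda_*\theta/4\ge\lambda_*\eps/8\qquad\text{for }\eps\le1/2.
\end{equation}

For $X\subseteq\F_q^n$, let $\dim X$ be its affine dimension, and let $\rk X=\dim X+1$, with $\rk\emptyset=0$. When speaking of spans and sums of points of $X$, we identify $x$ with $(x,1)\in\F_q^{n+1}$. A \emph{relation} on $X$ is a vector $c\in\F_q^X$ with $\sum_xc_x(x,1)=0$. The \emph{weight} $|c|$ of a vector is the size of its support.

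We compare two distributions on affine functions $T:\F_q^n\to\F_q$.
\begin{enumerate}
\item Under $\EE_1$, we pick a uniformly random coordinate $i$ and set $T(x)=x_i$.
\item Under $\EE_0$, the function $T$ is uniform. Equivalently, it is a uniform linear functional of $(x,1)$. Its values at affinely independent points are independent and uniform.
\end{enumerate}
The sets $\{x\in X:T(x)=z\}$, for $z\in\F_q$, are the \emph{buckets} of $X$. Let $N_z(X)$ denote their sizes, and put
\[ \pl(X)=\max_zN_z(X),\qquad Y_z(X)=N_z(X)-|X|/q. \]
Pairwise independence gives
\begin{equation}\label{eq:second}
\EE_0\sum_zY_z(X)^2\le|X|,\qquad\text{and hence}\qquad\EE_0\max_zY_z(X)\le\sqrt{|X|}.
\end{equation}

\section{A sufficient condition for list decodability}\label{sec:suff}

\begin{definition}
A linear code $\cC$ is \emph{$(\kappa,D)$-balanced} if, for all $d\le D$ and all linearly independent $v_1,\dots,v_d\in\cC$, the vector $(v_{1,i},\dots,v_{d,i})$ at a uniformly random coordinate $i$ has Shannon entropy at least $d(\ln q-\kappa)$ nats.
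\end{definition}

\begin{lemma}\label{lem:random}
If $\kappa>R\ln q$ and $D$ is fixed, a random linear code of rate $R$ is $(\kappa,D)$-balanced with probability $1-e^{-\Omega(n)}$.
\end{lemma}
\begin{proof}
There are at most $(n+1)^{q^d}$ empirical distributions on $\F_q^d$, and one of entropy $h$ arises from at most $e^{hn}$ tuples $(v_1,\dots,v_d)$. A linearly independent tuple lies in the code with probability at most $q^{-(1-R)nd}$. So the failure probability is at most $\sum_{1\le d\le D}(n+1)^{q^d}e^{-(\kappa-R\ln q)nd}$.
\end{proof}

Balance lets us pass from $\EE_0$ to $\EE_1$.

\begin{lemma}\label{lem:transfer}
Let $\cC$ be $(\kappa,D)$-balanced, let $X\subseteq\cC$ be nonempty with $\dim X\le D$, and let $\Phi(T)$ be a real function of $T|_X$. If $\Phi$ is unchanged by adding a constant to $T$, then
\begin{equation}\label{eq:transfer}
\EE_1\Phi(T)\le\kappa\dim X+\ln\EE_0e^{\Phi(T)}.
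\end{equation}
Without that assumption, for every $w\in\F_q^n$,
\begin{equation}\label{eq:transfer2}
\EE_1\Phi(T-w_i)\le\kappa\dim X+\ln q+\ln\EE_0e^{\Phi(T)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $x_0,\dots,x_d$ be an affine basis of $X$. An invariant $\Phi$ depends only on $(T(x_j)-T(x_0))_{j=1}^d$. This vector is uniform under $\EE_0$. Under $\EE_1$ its density $\nu$ with respect to the uniform distribution satisfies $\EE_1\ln\nu\le\kappa d$, by balance. Jensen's inequality gives $\EE_1(\Phi-\ln\nu)\le\ln\EE_0e^\Phi$, which proves \eqref{eq:transfer}. For \eqref{eq:transfer2}, apply \eqref{eq:transfer} to $\max_z\Phi(T-z)$, whose exponential has mean at most $q\,\EE_0e^\Phi$.
\end{proof}

From here through Section~\ref{ssec:large}, apart from the aside below, we assume that $\cC$ is $(\kappa,D)$-balanced with
\begin{equation}\label{eq:standing}
\kappa=(1-\gamma)\kappa_*,\qquad D=\frac{\ln q}{\gamma\kappa_*}>1.
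\end{equation}
We fix $w\in\F_q^n$ and let $\Lambda$ be the set of codewords within relative distance $\rho$ of $w$. Our goal is to bound $|\Lambda|$. The first part of the next lemma is the argument of~\cite{zp}.

\begin{lemma}\label{lem:basic}
We have $\rk\Lambda\le D$. If $\eps\le1/2$, no affine line contains more than $8/(\gamma\eps)$ points of $\Lambda$.
\end{lemma}
\begin{proof}
Suppose $X\subseteq\Lambda$ is affinely independent of size $d=\lfloor D\rfloor+1$. Taking $\Phi=\lambda_*Y_0(X)$ in \eqref{eq:transfer2} gives $\lambda_*\theta d\le\kappa d+\ln q+d\psi_*$. By \eqref{eq:kappa} this says $d\le D$, a contradiction.

Now suppose a line contains $m\ge2$ points of $\Lambda$. Let $x,y$ be two of them, and let $\beta$ be the fraction of coordinates on which $x$ and $y$ agree. Take $\Phi=\lambda_*(\ind{T(x)=T(y)}-1/q)$ in \eqref{eq:transfer}. This gives $\beta\le\alpha-\gamma\kappa_*/\lambda_*\le\alpha-\gamma\eps/8$. Wherever $x$ and $y$ differ, all $m$ points differ, so $m\alpha\le m\beta+1$.
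\end{proof}

In particular, Lemma~\ref{lem:transfer} applies to every nonempty subset of $\Lambda$.

\subsection{Aside: the exponents are optimal}\label{ssec:aside}
For fixed $q$, every code of positive rate needs lists of size $\Omega_q(1/\eps^2)$~\cite{gv}. For $q\ge1/\eps$, lists of size $\Omega(1/\eps)$ are needed, since a received word may copy each of $\lfloor1/(2\alpha)\rfloor$ codewords on an equal share of the coordinates. It remains to see that the field size $\Theta(\eps^{-2})$ in Theorem~\ref{thm:main} cannot be lowered. We adapt a bad set for linear hashing due to Alon, Dietzfelbinger, Miltersen, Petrank, and Tardos~\cite{admpt}.

\begin{proposition}
Let $q=s^2$ with $s\ge3$, and let $\eps=1/(2s)$. With probability $1-o(1)$, a random linear code of any positive rate has $q=1/(4\eps^2)$ codewords in some ball of radius $\rho$.
\end{proposition}
\begin{proof}
Let $u,v$ be a random pair of linearly independent codewords. With probability $1-o(1)$, each value of $(u_i,v_i)$ has frequency $q^{-2}+o(1)$. Fix $\beta\in\F_q\setminus\F_s$, and consider the $q$ distinct codewords $(au+v)/(b+\beta)$ with $a,b\in\F_s$. Where $u_i\ne0$, write $v_i/u_i=\xi+\zeta\beta$ with $\xi,\zeta\in\F_s$, and set $w_i=\zeta u_i$. The codeword indexed by $(a,b)$ agrees with $w$ there exactly when $a+\xi=\zeta b$. So its agreement is at least $(1-1/q)/s-o(1)$, which exceeds $\alpha$ because $q-1>2s$.
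\end{proof}

\section{A random linear code is list decodable near capacity}\label{sec:main}

\subsection{Short relations}
The following lemma is used for both small and large fields. Its point is that the bound in (iii) has only one factor of $|X|$.

\begin{lemma}\label{lem:cover}
Let $K\ge1$, and suppose that $|A|\le K\rk A$ for all $A\subseteq X$. For every integer $p\ge1$ there is a family $\mathcal S$ of subsets of $X$ such that
\begin{enumerate}
\item[(i)] every $S\in\mathcal S$ has $|S|\ge2$ and $\rk S\ge|S|-1$;
\item[(ii)] the support of every nonzero relation of weight at most $p$ contains a member of $\mathcal S$;
\item[(iii)] for each $j\ge1$, at most $2|X|(4pK)^j/j!$ members have size $j+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $|X|$, the empty case being trivial. Form $V\subseteq X$ by keeping each point independently with probability $1/(2K)$. The span of $V$ contains at most $K|V|$ points of $X$, and $\EE K|V|=|X|/2$. So some $x\in X$ lies outside this span with probability at least $1/2$. Fix this $x$, and replace $V$ by $V\setminus\{x\}$.

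Call $U\subseteq X\setminus\{x\}$ \emph{rich} if $x$ lies in the span of at most $p$ of its points. For each rich $U$, fix an affinely independent set $I(U)\subseteq U$ of at most $p$ points whose span contains $x$. With probability at least $1/2$, the set $V$ is not rich. In that case let $\mathcal G(V)$ consist of the inclusion-minimal $G\subseteq X\setminus\{x\}$ for which $V\cup G$ is rich. Otherwise let $\mathcal G(V)$ be empty. Let $n_j(V)$ count the members of size $j$.

By minimality, each $G\in\mathcal G(V)$ is disjoint from $V$ and contained in $I(V\cup G)$. It is also nonempty. Thus a given rich $U$ equals $V\cup G$ for at most $\binom pj$ pairs $(V,G)$ with $|G|=j$. The outcome $U\setminus G$ of the random set is at most $(2K)^j$ times as likely as the outcome $U$. Summing over $U$ gives $\EE n_j(V)\le\binom pj(2K)^j$, and so
\[ \EE\sum_{j=1}^p\frac{n_j(V)}{\binom pj(4K)^j}\le1. \]
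Hence some $V$ that is not rich has $n_j(V)\le2\binom pj(4K)^j$ for all $j$. Add the sets $G\cup\{x\}$, for $G\in\mathcal G(V)$, to the family for $X\setminus\{x\}$. Then (i) and (iii) hold. If a relation of weight at most $p$ involves $x$, the rest of its support is rich, so it contains a member of $\mathcal G(V)$. This proves (ii).
\end{proof}

\subsection{Fields of size $O(1/\eps^2)$}
Let $g(y)=e^y-1-y$, which is convex and nonnegative. To motivate the next lemma, suppose $X$ is a disjoint union of $K$ affinely independent sets of size $d$. H\"older's inequality gives $\EE_0g(\lambda Y_z(X)/K)\le e^{d\psi(\lambda)}-1$ for each $z$. Summing over $z$ would lose a factor of $q$. We use Lemma~\ref{lem:cover} to avoid this loss.

\begin{lemma}\label{lem:layer}
Let $X$ be a disjoint union of $K$ affinely independent sets, each of size at most $d$, and suppose that no line contains more than $m$ points of $X$. Let $0<\eta<1$ and $0<\lambda\le K$. Put $a=e^\lambda/(e^\lambda+q-1)$ and $\sigma=\min\{1,m/K\}$, and assume $\lambda a\le\eta/32$. Then, for an absolute constant $C_1$,
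\[ \sum_z\EE_0\,g\Bigl(\frac{(1-\eta)\lambda Y_z(X)}K\Bigr)\le d\lambda^2e^{d\psi(\lambda)}\Bigl(\frac1K+\frac{C_1}{\eta^4}(1+\lambda)^2\Bigl(\frac1q+qa^3\Bigr)e^{2\lambda\sigma}\Bigr). \]
\end{lemma}
\begin{proof}
All $q$ terms are equal, so we consider $z=0$. Let $\chi$ be a nontrivial additive character of $\F_q$, and let $\tau(s)=(e^s-1)/(e^s+q-1)$. For $b\in\F_q$,
\[ e^{s(\ind{b=0}-1/q)}=e^{\psi(s)}\Bigl(1+\tau(s)\sum_{c\ne0}\chi(cb)\Bigr). \]
For $A\subseteq X$ and a subspace $J\subseteq\F_q^{n+1}$, let $M_{A,J}(t)$ be the sum of $t^{|c|}$ over all $c\in\F_q^A$ with $\sum_xc_xx\in J$. Multiplying the identity over $x\in A$ and averaging gives
\begin{equation}\label{eq:fourier}
\EE_0\bigl[e^{sY_0(A)}\bigm|T|_J=0\bigr]=e^{|A|\psi(s)}M_{A,J}(\tau(s)).
\end{equation}
Set $\mu=\lambda/K\le1$ and $t=\tau(\mu)$. Then $qt\le e^\mu-1\le2\mu$.

\emph{Step 1: relations modulo a subspace.} Let $J$ be spanned by points of $X$ and have dimension $r\ge2$. Let $B$ be one of the $K$ independent sets. The vectors counted by $M_{B,J}$ form a linear space of dimension at most $r$, which projects injectively onto at most $r$ coordinates. Therefore
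\[ M_{B,J}(\tau(\lambda))\le(1+(q-1)\tau(\lambda))^r=(qa)^r. \]

We can do better if $r=2$ and $B\cap J=\emptyset$. The space then has no vector of weight one, so each pair of coordinates supports at most one nonzero vector up to scaling. At most three pairs support one. Indeed, two such vectors span the space, and either their supports are disjoint, in which case there is no third, or they cover only three coordinates. Since $\tau(\lambda)\le a$ and $qa\ge1$, we get
\[ M_{B,J}(\tau(\lambda))\le1+3qa^2+q^2a^3\le1+4q^2a^3. \]
When $r=2$, the set $X\cap J$ is collinear, so at most $\sigma K$ of the sets $B$ meet $J$. For those we use $(qa)^2\le e^{2\lambda}$.

By \eqref{eq:fourier} and H\"older's inequality, $e^{|X|\psi(\mu)}M_{X,J}(t)\le e^{d\psi(\lambda)}\prod_BM_{B,J}(\tau(\lambda))^{1/K}$. So for every $r\ge2$,
\begin{equation}\label{eq:theta}
e^{|X|\psi(\mu)}q^{-r}M_{X,J}(t)\le\Theta\,a^{(r-3)_+},\qquad\text{where }\Theta=(q^{-2}+4a^3)e^{2\lambda\sigma+d\psi(\lambda)}.
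\end{equation}

\emph{Step 2: relations of weight $p$.} Let $A_p$ be their number. The set $X$ satisfies the hypothesis of Lemma~\ref{lem:cover}. Take $S\in\mathcal S$ of size $j+1$, and let $J$ be its span, of dimension $r\ge\max\{2,j\}$. A relation restricts on $X\setminus S$ to a vector counted by $M_{X\setminus S,J}$, and each such vector has $q^{j+1-r}$ extensions to a relation. So the sum of $t^{|c|}$ over relations whose support contains $S$ is at most $(qt)^{j+1}q^{-r}M_{X,J}(t)$. Sum over $S$, use \eqref{eq:theta} and $|X|\le Kd$, and write $y=8p\lambda$:
\begin{align*}
e^{|X|\psi(\mu)}A_pt^p&\le4d\lambda\Theta\sum_{j\ge1}\frac{y^ja^{(j-3)_+}}{j!}
\le4d\lambda\Theta\,(y+y^2+y^3e^{ya})\\
&=O\bigl(d\lambda^2(1+\lambda)^2\Theta\,p^3e^{\eta p/4}\bigr).
\end{align*}

\emph{Step 3: summing over $p$.} Let $\mu'=(1-\eta)\mu$. For $0<s\le1$ we have
\[ (\ln\tau)'(s)=\frac{qe^s}{(e^s-1)(e^s+q-1)}\ge\frac1{2s}, \]
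so $\tau(\mu')\le e^{-\eta/2}t$. Since $\EE_0Y_0(X)=0$, equation \eqref{eq:fourier} with $J=\{0\}$ gives
\[ \EE_0g(\mu'Y_0(X))\le\bigl(e^{|X|\psi(\mu)}-1\bigr)+e^{|X|\psi(\mu)}\sum_{p\ge1}A_pt^pe^{-\eta p/2}. \]
By Step 2, the last term is $O(\eta^{-4}d\lambda^2(1+\lambda)^2\Theta)$. For the first term we use $e^s-1\le se^s$, together with $\psi(\mu)\le\mu^2/q$ and $K\psi(\mu)\le\psi(\lambda)$. These bound it by $d\lambda^2e^{d\psi(\lambda)}/(qK)$. Multiplying by $q$ finishes the proof.
\end{proof}

We now cut the list into layers to which Lemma~\ref{lem:layer} applies.

\begin{proposition}\label{prop:small}
If $q\le Q/\eps^2$, then $|\Lambda|\le C/\eps^2$, where $C$ depends only on $\gamma$ and $Q$.
\end{proposition}
\begin{proof}
Let $\eta=\gamma/100$. The letter $C$ denotes constants depending only on $\gamma$ and $Q$. We may assume $\eps\le\eps_0$ for a small $\eps_0(\gamma,Q)\le1/2$. Otherwise $q$ is bounded, and $\kappa_*\ge2\theta^2\ge\eps_0^2/2$ by Pinsker's inequality, so $|\Lambda|\le q^D\le C$.

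\emph{Step 1: the layers.} Let $B_1$ be a maximal affinely independent subset of $\Lambda$, let $B_2$ be one of $\Lambda\setminus B_1$, and so on. The span of each set contains all later ones. For $h\ge0$, let $d_h=(1+\eta)^h$, and let $X_h$ be the union of the $B_j$ with $d_h/(1+\eta)<|B_j|\le d_h$. Let $K_h$ be the number of these sets, and ignore empty layers. Then
\begin{equation}\label{eq:layers}
K_hd_h\le(1+\eta)|X_h|,\qquad\rk\bigcup_{h'\le h}X_{h'}\le d_h\le2D.
\end{equation}
Put $m=8/(\gamma\eps)$. We discard layer $h$ in two cases:
\[ \text{(a) }K_h<\lambda_*;\qquad\qquad\text{(b) }K_h<4m/\eta\ \text{ and }\ d_h<2\lambda_*/(\eta\kappa_*). \]
The $d_h$ grow geometrically. So by \eqref{eq:kappalow}, case (a) removes at most $C\lambda_*D\le C(\ln q)/\eps\le C/\eps^2$ points, and case (b) also removes at most $C/\eps^2$. Let $X$ be the union of the remaining layers. It is enough to bound $|X|$.

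\emph{Step 2: one layer.} Fix a remaining layer, and write $K=K_h$ and $d=d_h$. We apply Lemma~\ref{lem:layer} with $\lambda=(1-\eta)\lambda_*\le K$; the condition on lines is Lemma~\ref{lem:basic}. We have
\[ 1/q\le a\le\alpha,\qquad a\le e^\lambda/q\le2\alpha e^{-\eta\lambda_*},\qquad q\alpha^2\le C. \]
Since $\lambda_*\le2q\eps\le4q\theta$, we also have $\lambda_*\alpha\le(4+\lambda_*)\theta$. As $\lambda_*\le\ln(1+2Q/\eps)$, this gives the hypothesis $\lambda a\le\eta/32$ when $\eps_0$ is small. With \eqref{eq:kappalow}, it also gives
\[ \lambda^2(1/q+qa^3)\le C\lambda_*^2\alpha e^{-\eta\lambda_*}\le C\kappa_*(1+\lambda_*)e^{-\eta\lambda_*}. \]
Since (b) fails, $2\lambda\sigma\le\eta\lambda_*/2+\eta\kappa_*d$. Finally, $(1+\lambda_*)^3e^{-\eta\lambda_*/2}\le C$. So Lemma~\ref{lem:layer} yields
\[ \sum_z\EE_0g\bigl((1-\eta)^2\lambda_*Y_z(X_h)/K\bigr)\le(\lambda_*^2d/K+C\kappa_*d)\,e^{d(\psi_*+\eta\kappa_*)}. \]

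The ratio $g((1-\eta)y)/g(y)$ tends to $0$ as $y\to\infty$. Hence for each $\xi>0$ there is a $C_{\eta,\xi}$ with $g((1-\eta)y)\le C_{\eta,\xi}\,y^2+\xi g(y)$ for all real $y$. Choose $\xi$ small in terms of $\gamma$ and $Q$, and put $\lambda'=(1-\eta)^3\lambda_*$. Using \eqref{eq:second} for the quadratic term,
\begin{equation}\label{eq:onelayer}
\sum_z\EE_0g(\lambda'Y_z(X_h)/K)\le(C\lambda_*^2d/K+\eta\kappa_*d)\,e^{d(\psi_*+\eta\kappa_*)}.
\end{equation}

\emph{Step 3: adding the layers.} Starting from the empty set, add the remaining layers in increasing order of $h$. Let $\Delta_h$ be the change in $\max_zY_z$ when $X_h$ is added. It lies between $\min_zY_z(X_h)$ and $\max_zY_z(X_h)$, so \eqref{eq:onelayer} also bounds $\EE_0g(\lambda'\Delta_h/K_h)$. Put
\[ \Gamma_h=e^{d_h(\psi_*+2\eta\kappa_*)}\ge1+\eta\kappa_*d_h\,e^{d_h(\psi_*+\eta\kappa_*)}. \]
Then
\[ \EE_0e^{\lambda'\Delta_h/K_h}\le\Gamma_h\Bigl(1+\frac{\lambda'\EE_0\Delta_h}{K_h\Gamma_h}+\frac{C\lambda_*^2d_h}{K_h}e^{-\eta\kappa_*d_h}\Bigr). \]
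By \eqref{eq:layers}, $\Delta_h$ depends only on the values of $T$ on a set of dimension at most $d_h$. It is unchanged by adding a constant to $T$. So \eqref{eq:transfer} and $\ln(1+y)\le y$ give
\begin{equation}\label{eq:increment}
\EE_1\Delta_h\le\frac{K_hd_h}{\lambda'}(\kappa+\psi_*+2\eta\kappa_*)+\frac{\EE_0\Delta_h}{\Gamma_h}+C\lambda_*d_he^{-\eta\kappa_*d_h}.
\end{equation}

We sum this over $h$. The left sides add up to $\EE_1\max_zY_z(X)\ge\theta|X|$. By \eqref{eq:kappa}, \eqref{eq:kappalow}, and \eqref{eq:layers}, the first terms on the right add up to at most
\[ \frac{1+\eta}{(1-\eta)^3}\Bigl(1-\frac{\gamma-2\eta}4\Bigr)\theta|X|\le(1-\gamma/8)\,\theta|X|. \]
The partial sums of the $\EE_0\Delta_h$ are at most $\sqrt{|X|}$ by \eqref{eq:second}, and the weights $1/\Gamma_h\le1$ decrease. By summation by parts, the second terms add up to at most $\sqrt{|X|}$. Since $d_h\le C(d_h-d_{h-1})$, the third terms add up to at most $C\lambda_*\int_0^\infty e^{-\eta\kappa_*y}\,dy\le C/\eps$. Altogether $\gamma\theta|X|/8\le\sqrt{|X|}+C/\eps$, and so $|X|\le C/\eps^2$.
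\end{proof}

\subsection{Larger fields}\label{ssec:large}
Now assume $q\ge Q/\eps^2$, where $Q$ is sufficiently large in terms of $\gamma$. In this subsection let $\eta=\gamma/100$ and $\lambda=\ln(\alpha q)$. Since $q\alpha^2\ge Q$, and by \eqref{eq:kappa},
\begin{equation}\label{eq:largeq}
\lambda\ge\ln(Q/\alpha),\qquad\lambda\ge\tfrac12\ln q,\qquad\kappa\le(1-\gamma)\alpha\lambda.
\end{equation}
Define the convex sequence $f(0)=0$, $f(1)=1/4$, and $f(j)=j-1$ for $j\ge2$. The \emph{density} of a set $P$ with $|P|\ge2$ is $(|P|-1)/f(\dim P)$. Call $P$ \emph{critical} if none of its subsets has larger density. A pair has density $4$, so a critical set has density at least $4$.

We first show that large buckets cannot account for all of the agreement between a critical set and $w$.

\begin{lemma}\label{lem:piece}
If $P\subseteq\Lambda$ is critical, then $\EE_1(\pl(P)-2)_+\le(1-\gamma/2)\alpha|P|$.
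\end{lemma}
\begin{proof}
Let $|P|=\ell+1$, $r=\dim P$, and $U=(\pl(P)-2)_+/\ell\le1$. For $\eta\alpha\le u\le1$, put $\pi(u)=\PP_0\{U\ge u\}$. Constants $C$ in this proof depend only on $\gamma$. For large $Q$ we have $\eta uq\ge\eta^2e^\lambda\ge e^{(1-\eta)\lambda}$.

Let $j\ge1$ be an integer with $f(j-1)\le(1-\eta)uf(r)$. An affine subspace of dimension less than $j$ contains at most $1+(1-\eta)u\ell$ points of $P$. If $U\ge u$, some bucket has at least $u\ell+2$ points. Choosing points one at a time, we find at least $u(\ell+1)(\eta u\ell)^j$ affinely independent ordered $(j+1)$-tuples in that bucket. There are at most $(\ell+1)\ell^j$ such tuples in $P$, and $T$ is constant on each with probability $q^{-j}$. By Markov's inequality,
\begin{equation}\label{eq:tuples}
\pi(u)\le\frac{(\eta uq)^{-j}}u\le\frac{e^{-(1-\eta)\lambda(j-1)}}{\eta qu^2}.
\end{equation}

Let $\lambda'=(1-\eta)^3\lambda$. We claim that
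\begin{equation}\label{eq:tail}
e^{\lambda'ru}\pi(u)\le\frac C{qu^2}+\frac{C\lambda^2e^{-\eta\lambda}\alpha}u.
\end{equation}
There are four cases.
\begin{enumerate}
\item Suppose $ru\le1/\lambda$. Then \eqref{eq:tuples} with $j=1$ suffices.

\item Suppose $ru>1/\lambda$ and $r\le1/\eta$. By convexity of $f$ we may take $j=\lfloor(1-\eta)ru\rfloor+1$. Then $e^{\lambda'ru}\pi(u)\le e^{(1-\eta)\lambda}/(\eta qu^2)\le\eta^{-3}\lambda^2e^{-\eta\lambda}\alpha$.

\item Suppose $ru\ge1/2$ and $r>1/\eta$. Put $s=(1-\eta)uf(r)\ge(1-\eta)^2ru\ge1/4$. We may take $j=\lfloor s\rfloor+2$, because $f(j-1)=\max\{1/4,\lfloor s\rfloor\}\le s$. Since $j-1\ge s$, we get $e^{\lambda'ru}\pi(u)\le1/(\eta qu^2)$.

\item Suppose $1/\lambda<ru<1/2$ and $r>1/\eta$. Apply Lemma~\ref{lem:cover} to $P$ with $K=\ell/(r-1)$ and $p=3$. Every collinear triple either belongs to $\mathcal S$ or contains a pair from $\mathcal S$, and a line has at most $2K$ points of $P$. So there are $O(K^2\ell)=O(\ell^3/r^2)$ collinear triples. A bucket with at least $u\ell+2$ points contains at least $(u\ell)^3$ ordered triples of distinct points. Markov's inequality now gives
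\[ \pi(u)\le\frac1{q^2u^3}+\frac C{qr^2u^3}\le\frac{e^{-(1-\eta)\lambda}}{qu^2}+\frac{C\lambda^2e^{-\lambda}\alpha}u. \]
This suffices because $e^{\lambda'ru}\le e^{\lambda/2}$.
\end{enumerate}

Integrate \eqref{eq:tail}, using $q\alpha^2\ge Q$ and $\ln(1/(\eta\alpha))\le\lambda$. For large $Q$,
\[ \int_{\eta\alpha}^1e^{\lambda'ru}\pi(u)\,du\le C\alpha\bigl(1/Q+\lambda^3e^{-\eta\lambda}\bigr)\le\eta\alpha. \]
Hence $\EE_0e^{\lambda'r(U-\eta\alpha)_+}\le1+\lambda'r\eta\alpha$. By \eqref{eq:transfer} and \eqref{eq:largeq}, $\EE_1U\le2\eta\alpha+\kappa/\lambda'\le(1-\gamma/2)\alpha$.
\end{proof}

It follows that $w$ agrees with some member of $P$ on a fraction of coordinates proportional to $|P|$. This cannot happen for many critical sets that each avoid the span of the earlier ones.

\begin{proposition}\label{prop:large}
If $q\ge Q/\eps^2$ and $Q$ is large enough in terms of $\gamma$, then $|\Lambda|\le1+512/(\gamma^2\eps)$.
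\end{proposition}
\begin{proof}
Let $\Lambda_0=\Lambda$. While $|\Lambda_{j-1}|\ge2$, choose $P_j\subseteq\Lambda_{j-1}$ of maximum density $K_j$, and let $\Lambda_j$ consist of the points of $\Lambda$ outside the span of $P_1\cup\dots\cup P_j$. Each $P_j$ is critical, and $K_1\ge K_2\ge\dots\ge4$. Put $\Sigma=\sum_j|P_j|$.

We first bound $\Sigma$. We have $\EE_1N_{w_i}(P_j)\ge\alpha|P_j|$, and
\[ N_{w_i}(P_j)\le2\cdot\ind{N_{w_i}(P_j)\ge1}+(\pl(P_j)-2)_+. \]
So Lemma~\ref{lem:piece} gives $\PP_1\{N_{w_i}(P_j)\ge1\}\ge\gamma\alpha|P_j|/4$. Under $\EE_0$, each value of $T$ on $P_j$ is uniform given the values on the earlier sets. Hence $\Phi=\lambda\sum_j\ind{N_0(P_j)\ge1}$ satisfies $\EE_0e^\Phi\le\prod_j(1+e^\lambda|P_j|/q)\le e^{\alpha\Sigma}$. By \eqref{eq:transfer2}, \eqref{eq:standing}, and \eqref{eq:largeq},
\[ \lambda\gamma\alpha\Sigma/4\le\kappa D+\ln q+\alpha\Sigma=(\ln q)/\gamma+\alpha\Sigma\le2\lambda/\gamma+\alpha\Sigma. \]
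For large $Q$ we have $\lambda\ge8/\gamma$, and therefore $\Sigma\le16/(\gamma^2\alpha)$.

It remains to show that $|\Lambda|\le1+32\Sigma$. Let $s_j=\rk P_1+\dots+\rk P_j$, and define the nonincreasing function $K(y)=K_j$ for $s_{j-1}<y\le s_j$. Since $f(r)\ge(r+1)/8$ for $r\ge1$, we have $\int K(y)\,dy\le8\Sigma$.

For $h\ge0$, consider the steps $j$ with $2^h<s_j\le2^{h+1}$, if there are any, and let $j_0$ be the first. The points removed in these steps lie in $\Lambda_{j_0-1}$ and form a set of rank at most $2^{h+1}$. By the choice of $P_{j_0}$, their number is at most
\[ K_{j_0}2^{h+1}\le4\int_{2^{h-1}}^{2^h}K(y)\,dy. \]
Summing over $h$, at most $32\Sigma$ points are removed in all. At most one point remains.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:random}, with probability $1-e^{-\Omega(n)}$ the code is balanced with the parameters \eqref{eq:standing}, with $\gamma/2$ in place of $\gamma$. Let $Q_\gamma$ be the corresponding constant from Proposition~\ref{prop:large}. If $q\ge Q_\gamma/\eps^2$, that proposition bounds every list by $2049/(\gamma^2\eps)$, which proves both claims. Otherwise apply Proposition~\ref{prop:small} with $Q=Q_\gamma$.
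\end{proof}

\section{Generalizations}\label{sec:gen}
Balance is also useful at constant rates. The next lemma gives Theorem~\ref{thm:alphabet}. Splitting a set along a flag, as in~\cite{cz}, costs the logarithm of the size of each part, and these costs can add up to order $|X|\log|X|$. A concave term in the induction hypothesis pays for them unless every split is very uneven. In that case we argue directly.

\begin{lemma}\label{lem:flag}
Let $\cC$ be $(\kappa,D)$-balanced. Let $X\subseteq\cC$ have size $m\ge1$, with $\dim X\le D$ and $m^4\le q$. Then
\[ E(X):=(\ln q)\,\EE_1(\pl(X)-1)-\kappa(m-1)\le32(m-1)-3\ln m. \]
\end{lemma}
\begin{proof}
We use induction on $m$. The case $m=1$ is trivial, so let $d=\dim X\ge1$. A \emph{flat} is a nonempty intersection of $X$ with an affine subspace. Every flat belongs to a flag of flats $F_0\subset\dots\subset F_d=X$ with $\dim F_j=j$. Given a flag, let $P_0=F_0$ and $P_j=F_j\setminus F_{j-1}$, and put $m_j=|P_j|$.

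Let $\Phi_1+1$ be the largest number of parts $P_j$ met by one bucket. Then $\pl(X)-1\le\Phi_1+\sum_j(\pl(P_j)-1)$. A nonempty set $S$ with at most one point in each part is affinely independent, so $T$ is constant on it with probability $q^{1-|S|}$. Summing over these sets gives $\EE_0q^{\Phi_1}\le\prod_j(1+m_j)$. By \eqref{eq:transfer} and the induction hypothesis,
\[ E(X)\le\sum_{j=0}^d\bigl(E(P_j)+\ln(2m_j)\bigr)\le32(m-1)-30d-2\ln\prod_jm_j. \]
This proves the lemma if $\ln m\le10d$. It also does so if some flat $F$ has $\sqrt m\le|F|\le m-\sqrt m$. Indeed, a flag through $F$ has
\[ \prod_jm_j\ge\frac{|F|(m-|F|)}{(d+1)^2}\ge\frac{m^{3/2}}{2(d+1)^2}, \]
and so $2\ln\prod_jm_j\ge3\ln m-6d$.

We may therefore assume that $m>e^{10d}$, and that every flat has fewer than $\sqrt m$ or more than $m-\sqrt m$ points. Let $F$ be a minimal flat of the second kind, let $r=\dim F\ge1$, and take a flag with $F_r=F$. Put $\nu=|F|-\rk F$. Then $\nu\ge m/2\ge2r\sqrt m$.

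Let $\Phi_2$ equal $r$ if $T$ is constant on $F$, equal $0$ if $T$ is injective on $F$, and equal $1/2$ otherwise. Every flat properly contained in $F$ has fewer than $\sqrt m$ points. So in all three cases, every bucket $A$ of $X$ satisfies $|A\cap F|-\rk(A\cap F)\le\nu\Phi_2/r$. Also, $\rk A$ is at least $\rk(A\cap F)$ plus the number of parts $P_j$ with $j>r$ that $A$ meets. Writing $\Phi_3$ for the largest dimension of a bucket, we obtain
\[ \pl(X)-1\le\frac\nu r\Phi_2+\Phi_3+\sum_{j>r}(\pl(P_j)-1). \]
We have $\EE_0q^{\Phi_2}\le2+m^2/\sqrt q\le3$. Summing over subsets of $X$ gives $\EE_0q^{\Phi_3}\le2^m$. Apply \eqref{eq:transfer} to $\Phi_2\ln q$ on $F$ and to $\Phi_3\ln q$ on $X$. Since $\nu+d+\sum_{j>r}(m_j-1)=m-1$, the result is
\[ E(X)\le m\ln3+m\ln2+\sum_{j>r}E(P_j)\le2m+32\sqrt m. \]
This is less than $32(m-1)-3\ln m$ because $m>e^{10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alphabet}]
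By Lemma~\ref{lem:random}, the code is $(R\ln q+1/2,L)$-balanced with probability $1-e^{-\Omega(n)}$. For every set $X$ of $L+1$ codewords, Lemma~\ref{lem:flag} then gives $\EE_1\pl(X)<1+(R+\delta)L$. The left side bounds the sum of the fractional agreements of the members of $X$ with any word. So their average relative distance from that word exceeds $\frac L{L+1}(1-R-\delta)$. For the last statement take $L=\lceil1/\delta\rceil$, for which $(L+1)^4\le e^{8/\delta}$.
\end{proof}

The distribution of the code entered only through the containment probability in Lemma~\ref{lem:random}, so both theorems extend to other ensembles. Following Guruswami and Mosheiff~\cite{gm}, consider a linear code of dimension $Rn$ and any length in which every nonzero codeword $c$ has $|\EE_i\chi(c_i)|\le\beta$. Sample $n$ of its coordinates independently. By Fourier inversion, $d$ linearly independent codewords take any given value at a random coordinate with probability at most $q^{-d}+\beta$. So the sampled code contains a given linearly independent $d$-tuple with probability at most $q^{-(1-R)nd}e^{\beta q^dn}$. Hence Lemma~\ref{lem:random} holds for it when $\beta q^D<\kappa-R\ln q$, and Theorems~\ref{thm:main} and~\ref{thm:alphabet} hold when $\beta$ is a small enough constant.

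\section{Conclusion}
At any fixed fraction of capacity below one, a random linear code has list size $O(1/\eps^2)$ over every field, and $O(1/\eps)$ once the field size exceeds a constant times $1/\eps^2$. At constant rates, it achieves list size $O(1/\delta)$ with the optimal field size $2^{O(1/\delta)}$. Two questions remain. Our constants $C_\gamma$ and $Q_\gamma$ grow quickly as $\gamma\to0$, and we do not know whether they can be made polynomial in $1/\gamma$. Also, for $1/\eps\ll q\ll1/\eps^2$, we have not determined the list size for each individual field; it may depend on the subfields of $\F_q$.

\begin{thebibliography}{99}
\bibitem{admpt} N. Alon, M. Dietzfelbinger, P. B. Miltersen, E. Petrank, and G. Tardos. Linear hash functions. \emph{J. ACM}, 1999.
\bibitem{agglz} O. Alrabiah, Z. Guo, V. Guruswami, R. Li, and Z. Zhang. Random Reed-Solomon codes achieve list-decoding capacity with linear-sized alphabets. arXiv:2304.09445.
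\bibitem{cz} Y. Chen and Z. Zhang. Explicit folded Reed-Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. STOC 2025.
\bibitem{cgv} M. Cheraghchi, V. Guruswami, and A. Velingker. Restricted isometry of Fourier matrices and list decodability of random linear codes. arXiv:1207.1140.
\bibitem{gg} Goyal and Guruswami, 2026. Result quoted as stated in \cite[Section 1]{yz}.
\bibitem{ghk} V. Guruswami, J. H{\aa}stad, and S. Kopparty. On the list-decodability of random linear codes. arXiv:1001.1386.
\bibitem{gls} V. Guruswami, S. Li, and M. Singhal. Average-radius list-decodability of random linear codes. arXiv:2608.22663.
\bibitem{gm} V. Guruswami and J. Mosheiff. Punctured low-bias codes behave like random linear codes. FOCS 2022.
\bibitem{gv} V. Guruswami and S. Vadhan. A lower bound on list size for list decoding. \emph{IEEE Trans. Inform. Theory}, 2010.
\bibitem{kt} J. Katz and L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
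\bibitem{km} Kumar and Mon, 2026. Result quoted as stated in \cite[Section 1.3]{silas}.
\bibitem{lw} R. Li and M. Wootters. Improved list-decodability of random linear binary codes. arXiv:1801.07839.
\bibitem{mrrsw} J. Mosheiff, N. Resch, N. Ron-Zewi, S. Silas, and M. Wootters. LDPC codes achieve list decoding capacity. FOCS 2020.
\bibitem{pp} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.}, 2024.
\bibitem{rw14} A. Rudra and M. Wootters. Every list-decodable code for high noise has abundant near-optimal rate puncturings. arXiv:1310.1891.
\bibitem{rw18} A. Rudra and M. Wootters. Average-radius list-recovery of random linear codes: it really ties the room together. arXiv:1704.02420.
\bibitem{silas} S. Silas. The list size of random linear and LDPC codes at capacity. arXiv:2609.06570.
\bibitem{woo} M. Wootters. On the list decodability of random linear codes with large error rates. arXiv:1302.2261.
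\bibitem{yz} C. Yuan and R. Zhu. List size bounds for random linear codes: list decoding and average radius list decoding. arXiv:2609.01070.
\bibitem{zp} V. V. Zyablov and M. S. Pinsker. List concatenated decoding. \emph{Problemy Peredachi Informatsii}, 1981.
\end{thebibliography}
\end{document}
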